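# Absolutely Continuous Quasienergy Spectrum of the Schrödinger Equation Describing a 1d or 2d Crystal Driven by an Oscillating Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $i\partial_t\psi=(-i\nabla-A(t))^2\psi+V(x,t)\psi$ on $\mathbb R^d$, $d\le2$. The coefficients are smooth and periodic in time, and $V$ is periodic with respect to a lattice. Their size and frequency are unrestricted. We prove that the monodromy operator has purely absolutely continuous spectrum if $d=1$. The same holds for $d=2$ under an arithmetic condition satisfied by the square lattice, the hexagonal lattice and almost every other lattice. No condition is needed if $V$ is a trigonometric polynomial in $x$. This extends Thomas's theorem from static to driven crystals. In particular, no quasienergy band is flat, dynamic localization is never exact, and every state leaves every bounded region. For real quasimomentum the problem has no Fredholm theory. We regard the Bloch transform as a generating function on the unit circle, obtain an equation with compact operators inside the disk, and carry the eigenvalues from the circle into the disk.

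## 1 Introduction

### 1.1 Physical setting

An electron in a perfect crystal is not localized. For $-\Delta+V(x)$ with $V$ periodic, this is the theorem of Thomas [19]: no Bloch band is flat, and the spectrum is absolutely continuous. See [12] for its many extensions.

**Time-periodic driving.** A crystal in a laser field, a shaken optical lattice and an array of periodically curved waveguides are all modeled by

$$i\partial_t\psi=(-i\nabla-A(t))^2\psi+V(x,t)\psi,\qquad x\in\mathbb R^d. \tag{1.1}$$

Here $A$ and $V$ are real, smooth and $2\pi/\omega$-periodic in $t$, and $V$ is periodic in $x$ with respect to a lattice $\Gamma$. A uniform periodic electric field with zero time average takes this form after a change of gauge.

Driving can change the bands drastically. Dunlap and Kenkre [7] found that in a tight-binding chain the band collapses to a point at special amplitudes, so that wave packets stop spreading. This *dynamic localization* has been observed, approximately, with cold atoms [13]. In honeycomb structures, circular driving produces topological bands [15, 17].

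These predictions come from models with finitely many bands. In (1.1) energy is conserved only modulo $\omega$, and each band resonates with infinitely many others. One is led to ask whether a band of (1.1) can collapse exactly and, more generally, whether Thomas's theorem survives the driving.

### 1.2 Mathematical setting

The role of the Hamiltonian is played by the monodromy operator $U$, the propagator over one period. For potentials that decay in space, its spectral theory is well developed [14, 20]. In some such models bound states have been excluded at every field strength [4, 5].

Much less is known for crystals. Krichever [11] studied the Bloch solutions for $d=1$ in connection with the KP equation; they are explicit for finite-gap potentials. Sagiv and Weinstein [18] described the effect of weak, slow driving over long but finite times. On compact manifolds there are results on singular Floquet spectrum [9], slow energy growth [3, 6] and reducibility for small potentials [8]. These concern a single quasimomentum, whereas the spectral type of $U$ depends on how the quasienergies vary with it. We know of no earlier theorem that excludes eigenvalues of $U$ for general $V$, even for $d=1$ and weak driving.

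The obstruction is a lack of compactness. Thomas's proof uses discrete eigenvalues that depend analytically on the quasimomentum. Here the quasienergies at a fixed quasimomentum are typically dense, and a band has a dense set of avoided crossings.

## 2 Main Results

Throughout, $d\in\{1,2\}$. Let $\Gamma^*$ be the dual lattice and $\mathcal Q$ a closed fundamental cell of $\Gamma^*$. The Bloch decomposition gives $U=\int_{\mathcal Q}^\oplus U_k\,dk$.

We call a planar lattice *admissible* if one of the following holds.

* **(R)** There is $\alpha>0$ with $m\cdot m'\in\alpha\mathbb Z$ for all $m,m'\in\Gamma^*$.
* **(D)** For some basis $b_1,b_2$ of $\Gamma^*$, the number $\vartheta=b_1\cdot b_2/|b_1|^2$ is Diophantine. That is, for some $c,N>0$ we have $|j_1+\vartheta j_2|\ge c|j|^{-N}$ for all $j\in\mathbb Z^2\setminus\{0\}$.

The square and hexagonal lattices satisfy (R). Almost every lattice satisfies (D).

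**Theorem 1.** *For almost every $k$, the operator $U_k$ has pure point spectrum. Its eigenvalues have finite multiplicity and its eigenfunctions are smooth.*

**Theorem 2 (Absolute Continuity).** *The spectrum of $U$ is purely absolutely continuous in each of the following cases:*

*(a) $d=1$;*

*(b) $d=2$ and $\Gamma$ is admissible;*

*(c) $d=2$ and only finitely many spatial Fourier coefficients of $V$ are not identically zero.*

**Theorem 3 (Long Time Behavior).** *In the cases of Theorem 2, every $L^2$ solution of (1.1) satisfies*

$$\lim_{t\to\pm\infty}\int_{|x|\le r}|\psi(x,t)|^2dx=0\qquad\text{for every } r>0.$$

**Remark.** We do not treat $d\ge3$, nor general smooth potentials on the null set of non-admissible planar lattices.

### 2.1 Outline of the Mathematical Approach

The scheme has a parallel in the work of Costin, Costin, Jauslin and Lebowitz on photoemission [4]. They sample the wave function once per period and form a generating function, which inside the unit disk solves an equation with compact operators. They exclude bound states by continuing an identity from a unit circle into the disk, where it fails near the center.

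We take two analogous steps, but sample in space, along a lattice direction $e$. If $k$ is replaced by $k+ze$, the generating variable is an exponential of $iz$. Its unit circle is $\operatorname{Im}z=0$ and its disk is $\operatorname{Im}z>0$. We obtain a compact operator equation that remains valid in cones reaching the boundary at nonresonant points.

Singular spectrum would force an eigenvalue to have zero derivative on a boundary set of positive measure. By the uniqueness theorem of Riesz and Privalov, that eigenvalue would be constant in an open part of the disk. Thomas's estimate near the center rules this out.

For $d=2$ the main difficulty comes from fast waves traveling almost perpendicularly to $e$, which $\operatorname{Im}z$ hardly damps. We control them by averaging $V$ along their paths.

The clusters in §3 are a planar case of Bourgain's [3], and the normal form follows Howland [9] and Delort [6]. The Appendix is a KAM iteration of the type used in [1]. Theorems 1, 2 and 3 are proved in §4, §5 and §6, respectively.

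## 3 The Bloch transform of (1.1)

Rescale $x$ and $t$ so that $\omega=1$. Let $\bar A$ be the time average of $A$, let $y(t)=2\int_0^t(A-\bar A)$, and let $V_0(t)$ be the spatial average of $V$. The Kramers–Henneberger substitution

$$\psi(x,t)=\exp\Big(i\bar A\cdot x-i\int_0^t(|A-\bar A|^2+V_0)\Big)\,\phi(x+y(t),t)$$

removes $A$ and replaces $V$ by $V(x-y(t),t)-V_0(t)$. It preserves the hypotheses and conclusions of the theorems. We therefore assume that $A=0$ and $V_0=0$.

The Bloch transform of $\psi$ is $\sum_{\gamma\in\Gamma}e^{-ik\cdot(x+\gamma)}\psi(x+\gamma)$. We identify periodic functions with their Fourier coefficients, indexed by $m\in\Gamma^*$. Put $\langle m\rangle=1+|m|$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\mathfrak h_s$ be the space with norm $\|\langle m\rangle^su\|_{\ell^2}$, and set $\mathcal H_s=L^2(\mathbb T;\mathfrak h_s)$, $\mathcal H=\mathcal H_0$.

For $k\in\mathbb C^d$ the quasienergy operator is

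$$K(k)=-i\partial_t+E(k)+V,\qquad E(k)=\operatorname{diag}E_m(k),\quad E_m(k)=(m+k)\cdot(m+k).$$

Equations involving $K$ are understood componentwise, in distributions on $\mathbb T$. For real $k$ the propagator is bounded on each $\mathfrak h_s$. The map $u\mapsto u(0)$ then identifies solutions of $(K(k)-\lambda)u=0$ in $\mathcal H_s$ with solutions of $U_kv=e^{-2\pi i\lambda}v$ in $\mathfrak h_s$.

Fix a unit vector $e$ and a radius $\rho>\max_{\mathcal Q}|k|$. They are arbitrary until §5. The letter $c$ denotes positive constants depending on $V,\Gamma,e,\rho$. We set $\delta=1/30$.

### 3.1 Resonant clusters

Link two distinct points $m,m'\in\Gamma^*$ if

$$|m-m'|\le L^\delta\quad\text{and}\quad\big||m|^2-|m'|^2\big|\le L^{2\delta},\qquad L=\max(|m|,|m'|).$$

The connected components are called *clusters*. For a cluster $C$, choose $m_C\in C$ of minimal norm and put $L_C=\langle m_C\rangle$.

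**Lemma 4.** *The diameter and the cardinality of $C$ are at most $cL_C^{2\delta}$.*

*Proof.* Let $m$ be large and linked to $m+b$. Then $1/c\le|b|\le c|m|^\delta$ and $|m\cdot b|\le c|m|^{2\delta}$. This is impossible for $d=1$.

For $d=2$, it places $m$ within $c|m|^{2\delta}$ of the point $m_\perp$ of the line $m+\mathbb Rb$ nearest the origin. A second link at $m$ in an independent direction would give $|m|\le c|m|^{3\delta}$ by Cramer's rule, which is false.

Every point of this line has norm at least $|m|/2$, so both observations apply at each of its points that is linked along it. Hence the cluster stays on the line, within $c|m|^{2\delta}$ of $m_\perp$. The clusters without large points lie in a fixed ball. $\square$

### 3.2 A normal form

Let $\mathcal A^p$ consist of the matrices $B(k,t)$, holomorphic in $|k|<\rho+1$ and smooth in $t\in\mathbb T$, such that

$$|\partial_t^jB_{mm'}|\le c_{jN}\langle m\rangle^p\langle m-m'\rangle^{-N}\qquad\text{for all }j,N.$$

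Then $V\in\mathcal A^0$ and $\mathcal A^p\mathcal A^q\subset\mathcal A^{p+q}$. An element of $\mathcal A^p$ maps $\mathcal H_s$ to $\mathcal H_{s-p}$. So do its $k$-derivatives for $|k|\le\rho$, by Cauchy's estimates. If $X\in\mathcal A^p$ with $p\le0$, then $e^X-1\in\mathcal A^p$, since power series converge in each of the algebra norms defining $\mathcal A^0$.

**Lemma 5.** *There are $W,Z\in\mathcal A^0$ and $R\in\mathcal A^{-100}$, with $W^{-1}\in\mathcal A^0$, such that*

$$W^{-1}KW=\tilde K:=-i\partial_t+E+Z+R.$$

*The matrix $Z$ is block diagonal with respect to the clusters. For real $k$, $W$ is unitary and $Z,R$ are Hermitian.*

*Proof.* Consider $K'=-i\partial_t+E+Z+Y$, with $Z\in\mathcal A^0$ block diagonal, $Y\in\mathcal A^p$ and $p\le0$. Initially $Z=0$ and $Y=V$.

Split $Y=Y^d+Y^n+Y^s$. The part $Y^d$ contains the entries within clusters. The part $Y^n$ contains the entries between different clusters for which $|m-m'|\le L^\delta$ and $L=\max(|m|,|m'|)$ exceeds a large constant. The remainder $Y^s$ belongs to every $\mathcal A^q$.

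The pairs occurring in $Y^n$ are not linked, so

$$|E_m-E_{m'}|\ge L^{2\delta}-2(\rho+1)L^\delta\ge\tfrac12L^{2\delta}.$$

Thus $X_{mm'}=-Y^n_{mm'}/(E_m-E_{m'})$ defines an element of $\mathcal A^{p-2\delta}$. It is anti-Hermitian for real $k$, and $[K',X]+Y^n\in\mathcal A^{p-2\delta}$. Consequently

$$e^{-X}K'e^X=K'+\int_0^1e^{-sX}[K',X]e^{sX}ds=-i\partial_t+E+(Z+Y^d)+Y',$$

with $Y'\in\mathcal A^{p-2\delta}$. Finitely many such steps prove the lemma. $\square$

We write $K_C(k)$ for the restriction of $-i\partial_t+E+Z$ to $L^2(\mathbb T;\mathbb C^C)$, with domain $H^1$. It has compact resolvent, so $K_C-\lambda$ is Fredholm of index zero.

## 4 Proof of Theorem 1

Call $C$ *grazing* if $\min_{m\in C}|m\cdot e|\le L_C^{3\delta}$. For $d=1$ there are only finitely many grazing clusters. Put

$$\theta_C=L_C^{-5/4}\ \text{ if $C$ is grazing},\qquad\theta_C=L_C^{-3}\ \text{ otherwise}.$$

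A real pair $(k,\lambda)$ is *$L_0$-nonresonant* if $\operatorname{dist}(\lambda,\operatorname{spec}K_C(k))\ge\theta_C$ whenever $L_C\ge L_0$.

### 4.1 Eigenvalues are nonresonant

**Lemma 6.** *The following holds for almost every $k\in\mathcal Q$. If $\lambda\in\mathbb R$ and $0\ne u\in\mathcal H_{-2}$ solves $(\tilde K(k)-\lambda)u=0$, then $(k,\lambda)$ is $L_0$-nonresonant for some $L_0$, and $u\in\mathcal H_s$ for all $s$.*

*Proof.* Let $\Pi_M$ project onto the clusters with $L_C\le M$, and let $K^M$ be the compression of $\tilde K$ to its range. Take a cluster $C$ with $L=L_C$ large, and put $M=L^\delta$. Both $K_C$ and $K^M$ are systems of at most $cL^{2\delta}$ ordinary differential equations.

Move $k$ along a line parallel to $m_C$, at unit speed. By Rellich's theorem [10] applied to the monodromy matrices, each of the two spectra consists of at most $cL^{2\delta}$ analytic branches and their integer translates. The derivative of a branch is the expectation of the derivative of the operator. It lies in $[L,3L]$ for $K_C$, and is $O(L^\delta)$ for $K^M$.

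The difference of two branches, one of each kind, therefore has derivative in $[L/2,4L]$. On a bounded segment it passes $O(L)$ integers, and it stays within $2\theta_C$ of each on a set of length $O(\theta_C/L)$. By Fubini's theorem,

$$\big|\{k\in\mathcal Q:\operatorname{dist}(\operatorname{spec}K_C(k),\operatorname{spec}K^M(k))<2\theta_C\}\big|\le cL^{4\delta}\theta_C. \tag{4.1}$$

With $L\le L_C\le2L$ there are $O(L^2)$ clusters, of which $O(L^{1+3\delta})$ are grazing. Since $7\delta<1/4$, the bounds (4.1) are summable over $C$. Thus almost every $k$ belongs to only finitely many of these sets. Fix such a $k$.

For $u$ as in the statement,

$$\|(K^M-\lambda)\Pi_Mu\|=\|\Pi_MR(1-\Pi_M)u\|\le cM^{-98}\|u\|_{\mathcal H_{-2}}.$$

The norm $\|\Pi_Mu\|$ is bounded below for large $M$, and $K^M$ is self-adjoint. Since $98\delta>3$, we get $\operatorname{dist}(\lambda,\operatorname{spec}K^M)=o(\theta_C)$. This proves nonresonance.

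Finally, on each large cluster we have $u|_C=-(K_C-\lambda)^{-1}(Ru)|_C$. Hence $u\in\mathcal H_s$ implies $u\in\mathcal H_{s+97}$. $\square$

### 4.2 End of proof of Theorem 1

The embedding $\mathfrak h_2\subset\mathfrak h_0$ is Hilbert–Schmidt, and $U_k^{\pm1}$ are bounded on $\mathfrak h_2$. By the generalized eigenfunction expansion [2], the spectral measure of $U_k$ is carried by those $\zeta$, $|\zeta|=1$, for which $U_kv=\zeta v$ has a nonzero solution in $\mathfrak h_{-2}$.

By Lemmas 5 and 6, for almost every $k$ all these solutions lie in every $\mathfrak h_s$. The spectral measure is then carried by the countable set of eigenvalues. Each eigenspace is closed in $\mathfrak h_0$ and contained in the compactly embedded space $\mathfrak h_1$, so it is finite dimensional. $\square$

## 5 Proof of Theorem 2

### 5.1 Estimates inside the disk

We first state two lemmas. Write $z=\sigma+i\tau$. For $d=2$, let $e'$ be a unit vector orthogonal to $e$, and put $\partial'=e'\cdot\nabla$.

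**Lemma 7.** *Assume (a), (b) or (c), and let $\varepsilon>0$. There are a unit vector $e$, a number $c_0\in(0,1)$, a compact set $\mathcal G\subset\mathcal Q$ with $|\mathcal Q\setminus\mathcal G|<\varepsilon$, and a smooth real periodic potential $\bar V$, with the following properties.*

*(i) If $d=2$, then $V-\bar V=\partial'^2\Psi$ for a smooth function $\Psi$ periodic in $x$ and $t$.*

*(ii) Let $\bar K=-i\partial_t+E+\bar V$ and $\mathcal C=\{z:|\sigma|\le\min(\tau,c_0)\}$. For $k\in\mathcal G$, $z\in\mathcal C$, $\mu\in\mathbb R$ and $u\in\bigcap_sH^1(\mathbb T;\mathfrak h_s)$,*

$$\|(\bar K(k+ze)-\mu)u\|\ge c_0\tau\|u\|. \tag{5.1}$$

Once these objects have been chosen, we set

$$\tau_*=2+\|V-\bar V\|_\infty/c_0,\qquad\rho=\max_{\mathcal Q}|k|+\tau_*+2,$$

and apply §3 and §4 with this $e$ and this $\rho$.

**Lemma 8.** *There is $\eta\in(0,1)$, and for every $L_0$ there is $L_1$, with the following property. Let $k\in\mathcal G$ and $\lambda_0\in[0,1]$ form an $L_0$-nonresonant pair. If $z\in\mathcal C$, $\tau\le\tau_*$ and $|\lambda-\lambda_0|\le\eta\tau$, then*

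$$\|(K_C(k+ze)-\lambda)^{-1}\|\le L_C^4\qquad\text{for all }L_C\ge L_1. \tag{5.2}$$

### 5.2 Proof of Lemma 7

**Cases (a), (c) and (D).** Take $\bar V=0$. For $d=1$ take $e=1$. In case (D), take $e'$ parallel to $b_1$. In case (c), take $e'$ parallel to a vector of $\Gamma^*$ that is orthogonal to none of the frequencies of $V$.

In both planar cases, dividing the Fourier coefficients of $V$ by $-(m\cdot e')^2$ gives a smooth $\Psi$. In all three cases the numbers $m\cdot e$ form a discrete group $h\mathbb Z$.

Let $\mathcal G=\{k\in\mathcal Q:\operatorname{dist}(k\cdot e,h\mathbb Z)\ge2c_0\}$ with $c_0$ small. The operator $\bar K$ is diagonal in the Fourier basis, and

$$|\operatorname{Im}E_m(k+ze)|=2\tau|(m+k)\cdot e+\sigma|\ge2c_0\tau.$$

This gives (5.1).

**Case (R).** Take a primitive vector $b\in\Gamma^*$ of large length $\beta$, and put $e=b/\beta$. Let $\bar V$ be the part of $V$ with frequencies in $\mathbb Zb$. The numbers $m\cdot e'$ form a discrete group and vanish only for $m\in\mathbb Zb$, so (i) holds.

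The operator $\bar K(k)$ is a direct sum over the cosets $m+\mathbb Zb$. Each summand is a real constant plus

$$\mathcal K(\kappa)=-i\partial_t+p^2+\bar V,\qquad p=\operatorname{diag}(\beta j+\kappa)_{j\in\mathbb Z},\qquad\kappa=(m+k)\cdot e.$$

Lemma 11 in the Appendix provides a compact set $I_\beta\subset[0,\beta]$ whose complement has measure at most $\beta^{-4}$. For $\kappa\in I_\beta$ there is a unitary $\mathcal U$ such that $\mathcal U^*\mathcal K(\kappa)\mathcal U$ is real and diagonal in the Fourier basis, and $\|\mathcal U^*p\,\mathcal U-p\|\le\beta^{-3}$.

Let $\mathcal G$ consist of those $k\in\mathcal Q$ for which, for every $m$,

$$(m+k)\cdot e\in I_\beta+\beta\mathbb Z\qquad\text{and}\qquad|(m+k)\cdot e|\ge\beta^{-2}.$$

Since $m\cdot e\in(\alpha/\beta)\mathbb Z$, it takes at most $\beta^2/\alpha$ values modulo $\beta$. The two conditions therefore exclude sets of measure $O(\beta^{-2})$ and $O(\beta^{-1})$, with constants depending only on $\Gamma$. Choose $\beta$ so large that their sum is less than $\varepsilon$, and put $c_0=\beta^{-2}/2$.

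We have $\mathcal K(\kappa+z)=\mathcal K(\kappa)+2zp+z^2$. After conjugation by $\mathcal U$, this is a diagonal operator plus an error of norm at most $2|z|\beta^{-3}\le3\tau\beta^{-3}$. The diagonal entries have imaginary parts $2\tau(\beta j+\kappa+\sigma)$, of modulus at least $\tau\beta^{-2}$. This proves (5.1). $\square$

### 5.3 Proof of Lemma 8

Let $L=L_C\ge L_0$ be large. Since the index is zero, it suffices to bound $\|(K_C(k+ze)-\lambda)u\|$ below by $L^{-4}$ for unit vectors $u$. As $|z|\le\sqrt2\,\tau$, we have, in operator norm,

$$K_C(k+ze)-\lambda=K_C(k)-\lambda_0+2z\operatorname{diag}(m\cdot e)+O(\tau). \tag{5.3}$$

**Non-grazing clusters.** Put $q=\min_C|m\cdot e|>L^{3\delta}$. By Lemma 4, $m\cdot e$ has constant sign on $C$ and modulus at most $2q$.

The imaginary part of (5.3) is then definite, which gives the lower bound $q\tau$. Nonresonance gives the lower bound $\theta_C-7q\tau$. The larger of the two is at least $\theta_C/8\ge L^{-4}$.

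**Grazing clusters.** Now $d=2$. If $\tau\le L^{-3/2}$, then (5.3) and nonresonance give the lower bound

$$L^{-5/4}-cL^{3\delta}\tau\ge\tfrac12L^{-5/4}.$$

For larger $\tau$ we compare with $\bar K$. All operators below are evaluated at $k+ze$. Put $a=m_C\cdot e'$, so that $|a|\ge L/2$. Let $P=\operatorname{diag}(m+k+ze-ae')$, which is $-i\nabla$ plus a constant vector. With $K'=-i\partial_t+P\cdot P+\bar V$, we have

$$\bar K=a^2+2a\,e'\cdot P+K',\qquad K=\bar K+\partial'^2\Psi.$$

Define

$$F=1+\frac{F_1}a+\frac{F_2}{a^2},\qquad F_1=\tfrac i2\partial'\Psi,\qquad F_2=-\tfrac14[\Psi,K']-\tfrac18(\partial'\Psi)^2.$$

Since $[g,e'\cdot P]=i\partial'g$ for any function $g$,

$$2[F_1,e'\cdot P]+\partial'^2\Psi=0,\qquad2[F_2,e'\cdot P]+[F_1,K']+F_1\partial'^2\Psi=0.$$

Hence

$$FK-\bar KF=a^{-2}\big([F_2,K']+F_2\,\partial'^2\Psi\big). \tag{5.4}$$

The operator $F_2$ has degree at most one in $P$, and the bracket in (5.4) has degree at most two. Their coefficients are smooth periodic functions independent of $a$, and neither contains $\partial_t$.

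On $C$ we have $|m-ae'|\le cL^{3\delta}$. Therefore, for $B\in\mathcal A^p$, $0\le j\le2$ and $w$ supported in $C$,

$$\|\langle m-ae'\rangle^jBw\|\le cL^{3\delta j+p}\|w\|. \tag{5.5}$$

Put $v=Wu$. Then (5.5) and the boundedness of $W^{-1}$ give $\|Fv\|\ge1/c$. Lemma 5 gives

$$(K-\lambda_0)v=W(K_C-\lambda_0)u+WRu.$$

Combining (5.1), (5.4) and (5.5), we obtain

$$c_0\tau\|Fv\|\le\|(\bar K-\lambda_0)Fv\|\le c\|(K_C-\lambda_0)u\|+cL^{6\delta-2}.$$

Thus $\|(K_C-\lambda_0)u\|\ge2\eta\tau-cL^{-9/5}$ for some $\eta\in(0,1)$ independent of $L_0$. Replacing $\lambda_0$ by $\lambda$ costs at most $\eta\tau$. For $\tau\ge L^{-3/2}$, what remains is at least $\frac12\eta L^{-3/2}\ge L^{-4}$. $\square$

### 5.4 The equation with compact operators

Fix $L_0$, the corresponding $L_1$ (which we take large), and a line $k(z)=k^\perp+ze$ with $k^\perp$ real and orthogonal to $e$. Let

$$\mathcal D=\{(z,\lambda)\in\mathbb C^2:|k(z)|<\rho,\ |\lambda|<\rho\}.$$

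Call a point of $\mathcal D$ *regular* if $G_C=(K_C(k(z))-\lambda)^{-1}$ exists and has norm at most $L_C^4$ for all $L_C\ge L_1$.

Let $\Pi$ project onto the finitely many remaining clusters. For these, put $G_C=(K_C-\lambda-i\gamma)^{-1}$, with $\gamma>0$ so large that the inverses exist throughout $\mathcal D$. Set

$$B=R+i\gamma\Pi,\qquad G=\bigoplus_CG_C.$$

At a regular point, $G$ inverts $\tilde K-\lambda-B$ and maps $\mathcal H_s$ to $\mathcal H_{s-4}$. The operator $B$ maps $\mathcal H_s$ to $\mathcal H_{s+100}$.

**Lemma 9.** *There is a family $T(z,\lambda)$ of bounded operators on $\mathcal H$, of class $C^1$ on $\mathcal D$ in the real sense, such that $T-1$ is compact. At each regular point:*

*(i) $T=1+BG=(\tilde K-\lambda)G$, the Cauchy–Riemann equations hold in both variables, and $\partial_\lambda T=BG^2$;*

*(ii) $G$ maps $\ker T$ bijectively onto the space of solutions of $(\tilde K-\lambda)u=0$ in $\mathcal H$, and these solutions lie in every $\mathcal H_s$.*

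*Proof.* Let $L=L_C\ge L_1$ and $G^0=(-i\partial_t+i)^{-1}$. From

$$G_C=G^0+G^0(i+\lambda-E-Z)G_C$$

and $\|G^0\|_{HS}\le cL^\delta$, we get $\|G_C\|_{HS}\le L^7$ at regular points.

Choose a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define

$$\tilde G_C=\chi\big(L^{-15}\|G_C\|_{HS}^2\big)\,G_C,$$

with $\tilde G_C=0$ where the inverse does not exist. The norm of $G_C$ tends to infinity at the boundary of its domain of existence, so $\tilde G_C$ is smooth on $\mathcal D$. It equals $G_C$ near every regular point. The first derivatives of $K_C-\lambda$ are $O(L)$, so the $C^1$ norm of $\tilde G_C$ is $O(L^{16})$. For $L_C<L_1$ put $\tilde G_C=G_C$.

The restriction of $B$ to $C$ has $C^1$ norm $O(L_C^{-100})$. Hence $T=1+\sum_CB\tilde G_C$ converges in $C^1$, and each term of the sum is compact. Termwise differentiation gives (i).

If $Tg=0$, then $g=-BGg$, and iteration shows that $g$ and $Gg$ lie in every $\mathcal H_s$. Also $(\tilde K-\lambda)Gg=0$. Conversely, a solution $u$ satisfies $u=Gg$ with $g=-Bu$, and then $Tg=0$. This proves (ii). $\square$

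### 5.5 Continuation of an eigenvalue into the disk

We use the Riesz–Privalov theorem [16, Ch. 6] in the following form. Let a function be holomorphic in a Jordan domain with rectifiable boundary and continuous on its closure. If it vanishes on a boundary set of positive length, then it vanishes identically.

Fix $r\ge1$. Let $\mathcal Z$ be the set of $(\xi,\lambda)\in\mathbb R\times[0,1]$ such that:

* $k(\xi)\in\mathcal G$;
* $(k(\xi),\lambda)$ is $L_0$-nonresonant;
* $\lambda$ is an eigenvalue of $K(k(\xi))$ of multiplicity $r$.

By Lemma 8 with $z=0$, every point of $\mathcal Z$ is regular.

**Proposition 10.** *If $\mathcal N\subset[0,1]$ has measure zero, then so does the set of $\xi$ such that $(\xi,\lambda)\in\mathcal Z$ for some $\lambda\in\mathcal N$.*

*Proof.* By the Lindelöf property, it suffices to work near one point $(\xi_*,\lambda_*)\in\mathcal Z$.

**Reduction to a matrix.** At this point, let $u_1,\dots,u_r$ be an orthonormal basis of $\ker(\tilde K-\lambda_*)$. The vectors $g_j=-Bu_j$ form a basis of $\ker T$, and $Gg_j=u_j$. Choose vectors $g^i$ with $\langle g^i,g_j\rangle=\delta_{ij}$.

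Since $\tilde K$ is symmetric, $\langle u_i,Tg\rangle=\langle u_i,(\tilde K-\lambda_*)Gg\rangle=0$ for $g$ supported in finitely many clusters, and hence for all $g$. As $T$ has index zero, the $u_i$ span the orthogonal complement of its range.

It follows that, for $(z,\lambda)$ near $(\xi_*,\lambda_*)$ and each $j$, the system

$$T(z,\lambda)g=\sum_i\mathcal M_{ij}u_i,\qquad\langle g^i,g\rangle=\delta_{ij}\quad(1\le i\le r)$$

has a unique solution $(g,\mathcal M_{1j},\dots,\mathcal M_{rj})$. The $r\times r$ matrix $\mathcal M(z,\lambda)$ is $C^1$ and satisfies the Cauchy–Riemann equations at regular points. Moreover, $\dim\ker\mathcal M=\dim\ker T$.

At the base point $\mathcal M=0$, and

$$\partial_\lambda\mathcal M_{ij}=\langle u_i,BG^2g_j\rangle=\langle u_i,(T-1)u_j\rangle=-\delta_{ij}.$$

By the implicit function theorem, $\operatorname{tr}\mathcal M=0$ defines a $C^1$ function $\lambda=\Lambda(z)$ on a complex neighborhood of $\xi_*$. Differentiating this equation shows that $\bar\partial\Lambda(z)=0$ whenever $(z,\Lambda(z))$ is regular.

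Near the base point, $\mathcal M$ vanishes on $\mathcal Z$, so $\mathcal Z$ lies on the graph of $\Lambda$. For a small closed interval $I$ about $\xi_*$, put

$$J=\{\xi\in I:(\xi,\Lambda(\xi))\in\mathcal Z\},\qquad J_0=\{\xi\in J:\partial_\xi\Lambda(\xi)=0\}.$$

These sets are compact, since the multiplicity condition here reads $\mathcal M=0$.

The function $\Lambda$ is real on $J$. Thus each point of $J\setminus J_0$ is either isolated in $J$, or has a neighborhood on which $\operatorname{Re}\Lambda$ is a diffeomorphism. Hence $(J\setminus J_0)\cap\Lambda^{-1}(\mathcal N)$ has measure zero. It remains to prove that $|J_0|=0$.

**Passing into the disk.** Suppose that $|J_0|>0$, and choose a density point of $J_0$. At this point $\partial_\xi\Lambda=\bar\partial\Lambda=0$, so the full differential of $\Lambda$ vanishes. Its norm is therefore at most $\eta/2$ in a small disk about the point.

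Choose $\tau_1<c_0$ much smaller than the radius of this disk. Near its center, choose a compact set $J_1\subset J_0$ of positive measure and of diameter less than $\tau_1$. Define

$$\Omega=\{\xi+i\tau:\operatorname{dist}(\xi,J_1)<\tau<\tau_1\}.$$

This is a Jordan domain with rectifiable boundary, and $J_1\subset\partial\Omega$.

Every point of $\Omega$ has the form $\xi+z$ with $\xi\in J_1$ and $|\sigma|<\tau<c_0$. For such a point,

$$|\Lambda(\xi+z)-\Lambda(\xi)|\le\tfrac12\eta|z|\le\eta\tau.$$

By Lemma 8, the graph of $\Lambda$ over $\Omega$ consists of regular points. Thus $\Lambda$ and $\mathcal M(\cdot,\Lambda(\cdot))$ are holomorphic in $\Omega$.

Both $\Lambda'$ and $\mathcal M(\cdot,\Lambda(\cdot))$ are continuous on $\overline\Omega$ and vanish on $J_1$. By the Riesz–Privalov theorem, they vanish identically. Fix $\xi_1\in J_1$ and put $\lambda_0=\Lambda(\xi_1)\in[0,1]$. We conclude that

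$$\ker T(z,\lambda_0)\ne\{0\}\qquad\text{for all }z\in\Omega. \tag{5.6}$$

**The contradiction.** Consider the convex domain

$$\mathcal O=\xi_1+\{\sigma+i\tau:|\sigma|<\min(\tau,c_0),\ \tau<\tau_*\}.$$

By Lemma 8, $(z,\lambda_0)$ is regular for every $z\in\mathcal O$. Hence $T(\cdot,\lambda_0)$ is holomorphic in $\mathcal O$.

At $z=\xi_1+i(\tau_*-1)$, estimate (5.1) gives

$$\|(K-\lambda_0)u\|\ge\big(c_0(\tau_*-1)-\|V-\bar V\|_\infty\big)\|u\|=c_0\|u\|.$$

By Lemmas 5 and 9, $T$ is injective at this point. The analytic Fredholm theorem then shows that $T(\cdot,\lambda_0)$ is invertible outside a discrete subset of $\mathcal O$. This contradicts (5.6), because $\mathcal O\cap\Omega$ is open and nonempty. $\square$

### 5.6 End of proof of Theorem 2

Let $\mathcal N\subset[0,1]$ be a Borel set of measure zero, and put $S=e^{-2\pi i\mathcal N}$. Suppose that $\mathbf 1_S(U)\ne0$. Then the measurable set $X=\{k\in\mathcal Q:\mathbf 1_S(U_k)\ne0\}$ has positive measure.

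Apply Lemma 7 with $\varepsilon<|X|$, so that $|X\cap\mathcal G|>0$. By Theorem 1 and Lemma 6, for almost every $k\in X\cap\mathcal G$ the operator $K(k)$ has an eigenvalue $\lambda\in\mathcal N$. This eigenvalue has some finite multiplicity $r$, and $(k,\lambda)$ is $L_0$-nonresonant for some integer $L_0$.

There are countably many pairs $(L_0,r)$. By Proposition 10, the set of such $k$ meets every line parallel to $e$ in a null set. Fubini's theorem gives $|X\cap\mathcal G|=0$, a contradiction.

Thus $\mathbf 1_S(U)=0$ for every null set $S$, and the spectrum is purely absolutely continuous. $\square$

## 6 Long time behavior: proof of Theorem 3

Write $\psi(2\pi n+s)=U(s)U^n\psi_0$, where $0\le s\le2\pi$ and $U(s)$ is the propagator. By Theorem 2 and the Riemann–Lebesgue lemma, $U^n\psi_0\to0$ weakly as $n\to\pm\infty$.

Let $P_M$ be the Fourier multiplier that acts in each fiber as the projection onto $|m|\le M$. By Theorem 1, for almost every $k$ the orbit of the $k$-component of $\psi_0$ is precompact. Dominated convergence in $k$ then gives

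$$\lim_{M\to\infty}\sup_t\|(1-P_M)\psi(t)\|=0.$$

For fixed $M$ and $r$, the operators $\mathbf 1_{|x|\le r}P_MU(s)$ are compact and norm continuous in $s$. They therefore send $U^n\psi_0$ to zero in norm, uniformly in $s\in[0,2\pi]$. Letting first $|n|\to\infty$ and then $M\to\infty$ proves the theorem. $\square$

## Appendix A. Diagonalization for the averaged potential

We use the notation of case (R) in §5.2.

**Lemma 11.** *If $\beta$ is large, there is a compact set $I_\beta\subset[0,\beta]$ with $|[0,\beta]\setminus I_\beta|\le\beta^{-4}$ and the following property. For each $\kappa\in I_\beta$ there is a unitary $\mathcal U$ on $L^2(\mathbb T;\ell^2(\mathbb Z))$ such that*

$$\mathcal U^*\mathcal K(\kappa)\mathcal U=-i\partial_t+D,\qquad\|\mathcal U^*p\,\mathcal U-p\|\le\beta^{-3},$$

*where $D$ is real, diagonal and independent of $t$.*

*Proof.* Constants in this proof are absolute. Let $\|\cdot\|_{\rm Lip}$ be the supremum plus the Lipschitz constant in $\kappa$, taken on the current parameter set. For a matrix $B(\kappa,t)$ with Fourier coefficients $\hat B(n)$ in time, put

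$$|B|_s=\sum_{n,l}(1+|n|+|l|)^s\sup_j\|\hat B_{j+l,j}(n)\|_{\rm Lip}.$$

The norm $|\cdot|_0$ is submultiplicative and dominates the operator norm. Also,

$$|BB'|_{61}\le c\big(|B|_{61}|B'|_0+|B|_0|B'|_{61}\big).$$

Since $V$ is smooth and all frequencies of $\bar V$ have length at least $\beta$, we have $|\bar V|_{61}\le\beta^{-40}$ for large $\beta$.

Set $N_0=\beta$ and $N_{\nu+1}=N_\nu^{3/2}$. Starting from $D_0=p^2$ and $R_0=\bar V$, we construct unitarily equivalent operators $-i\partial_t+D_\nu+R_\nu$, with $D_\nu=\operatorname{diag}(d_j^\nu)$, such that

$$|R_\nu|_0\le N_\nu^{-40},\qquad|R_\nu|_{61}\le1,\qquad\|d^\nu_j-d^0_j\|_{\rm Lip}\le1. \tag{A.1}$$

We drop the index $\nu$ within a step.

**Excluding parameters.** Remove those $\kappa$ for which

$$|n+d_{j+l}-d_j|<N^{-8}\quad\text{for some } j,n,l \text{ with } l\ne0,\ |n|+|l|\le N.$$

We have $d^0_{j+l}-d^0_j=\beta l(\beta(2j+l)+2\kappa)$. Hence only $|j|\le2N$ can occur, and the difference quotients in $\kappa$ of each divisor have modulus at least $2\beta-2\ge1$. The removed set has measure at most $cN^{-5}$. The sum over $\nu$ is at most $\beta^{-4}$.

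**Conjugation.** Split $R=R^0+R^<+R^>$ according to whether $|n|+|l|$ is zero, lies in $(0,N]$, or exceeds $N$. Define

$$\hat X_{j+l,j}(n)=-\frac{\hat R^<_{j+l,j}(n)}{n+d_{j+l}-d_j}.$$

Then $X$ is anti-Hermitian and $[-i\partial_t+D,X]=-R^<$. The reciprocal divisors have Lipschitz norm at most $N^8+N^{16}(2\beta N+2)\le N^{19}$. Thus $|X|_s\le N^{19}|R|_s$.

Conjugation by $e^X$ gives $D_+=D+R^0$ and

$$R_+=R^>+\int_0^1e^{-sX}[R-(1-s)R^<,X]e^{sX}ds.$$

Since $|X|_0\le N^{-21}$, the product estimates yield

$$|R_+|_0\le N^{-61}|R|_{61}+cN^{19}|R|_0^2\le N^{-60},\qquad|R_+|_{61}\le(1+cN^{-21})|R|_{61}.$$

The first bound equals $N_{\nu+1}^{-40}$. The product of the factors $1+cN_\nu^{-21}$ is at most $2$, and $\sum N_\nu^{-40}\le1$. So (A.1) holds at every step.

**The limit.** On the remaining compact set $I_\beta$, the product $e^{X_0}e^{X_1}\cdots$ converges in norm to a unitary $\mathcal U$. The operators $D_\nu-D_0+R_\nu$ converge in norm to a real diagonal operator independent of $t$. Passing to the limit in the resolvents gives the first assertion.

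Finally, $\|[p,X_\nu]\|\le\beta N_\nu|X_\nu|_0\le N_\nu^{-19}$. Hence $\|\mathcal U^*p\,\mathcal U-p\|\le\sum_\nu N_\nu^{-19}\le\beta^{-3}$. $\square$
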